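# Étale covers of $p$-adic curves with prescribed local behaviour: the solvable section conjecture and the Liu–Zhu conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve of genus at least 2 over a finite extension $K$ of $\mathbb Q_p$, and let $\ell\ne p$ be a prime. We show that $X$ has a rational point as soon as its geometrically 22-step solvable pro-$\{p,\ell\}$ fundamental group has a section. This proves the pro-solvable section conjecture over $K$, and the pro-$\Sigma$ one whenever $\Sigma\supsetneq\{p\}$. We also prove the conjecture of Liu and Zhu for projective curves over $K$: a de Rham local system becomes semistable at all classical points on a finite *étale* cover. Both results come from a construction of finite étale covers that extract a prescribed root at a prescribed Berkovich point.

## 1. Introduction

Throughout, $K$ is a finite extension of $\mathbb Q_p$ with absolute Galois group $G_K$. We fix a prime $\ell\neq p$ and a set of primes $\Sigma\supseteq\{p,\ell\}$.

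### 1.1. Sections

Let $X/K$ be a smooth projective geometrically connected curve of genus at least 2. Let $\Delta$ be the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\bar K})$, with closed derived series $\Delta^{(d)}$. The group $\pi_1(X)$ has a quotient
$$1\to \Delta/\Delta^{(d)}\to \Pi_d(X)\to G_K\to 1 .$$
A continuous section is *geometric* if it comes from a point of $X(K)$.

**Previous results.**

- Koenigsmann [Ko] proved the birational $p$-adic section conjecture. Pop [Po] proved a $\mathbb Z/p$-metabelian form of it.
- Pop and Stix [PS] showed that every section of $\pi_1(X)$ fixes a valuation.
- Mochizuki and Tsujimura [MT], extending work of Tamagawa and of Lepage [Le], proved resolution of nonsingularities.
- In 2026 OpenAI [O] announced a proof of the $p$-adic section conjecture, the statement for the full group $\pi_1(X)$.

The statement for $\pi_1(X)$ does not formally imply one for its quotients, because sections need not lift. Indeed, there are non-geometric sections of geometrically pro-$p$ quotients (Hoshi [Ho]) and of geometrically metabelian quotients (Saïdi [Sa2]). In October 2026, [A2] recorded that detection in small quotients was not known for the section conjecture, even for curves.

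**Theorem A.**

1. $X(K)\ne\emptyset$ if and only if $\Pi_{22}(X)\to G_K$ has a section.
2. For every $n$, a section of $\Pi_n(X)$ is geometric if and only if it lifts to $\Pi_{n+22}(X)$.

The constant 22 is independent of $p$, $\ell$, $K$ and $X$. I have not tried to optimize it.

**Corollary B.** Let $\mathcal C$ be a class of finite groups that is closed under subgroups, quotients and extensions and contains $\mathbb Z/p$ and $\mathbb Z/\ell$. Let $U/K$ be a hyperbolic curve with smooth compactification $\bar U$. Every section of the geometrically pro-$\mathcal C$ fundamental group of $U$ lies in a decomposition group of a point of $\bar U(K)$. If $U$ is proper, then $U(K)$ is in bijection with the set of conjugacy classes of sections.

This includes the pro-solvable and pro-$\Sigma$ section conjectures. Neither prime can be dropped. The pro-$p$ statement fails by [Ho]. Without $p$, two points with the same reduction on a curve of good reduction give the same section.

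### 1.2. De Rham local systems

Liu and Zhu [LZ] conjectured that a de Rham local system becomes semistable at every classical point on a finite étale cover. Shimizu [Sh] proved potential semistability near each classical point. Diao, Moon and Yao [DMY] proved it for projective curves using a finite cover that may be *ramified*, and they note that this is weaker than the conjecture. The recent preprint [A3] addresses the local form of the conjecture.

**Theorem C.** Let $X$ be a smooth projective curve over $K$, of any genus, and let $\mathbb L$ be a de Rham $\mathbb Z_p$-local system on $X$. There is a finite étale surjection $Y\to X$ such that $\mathbb L|_Y$ is semistable at every classical point.

Higher dimensions and infinite residue fields are not treated here.

### 1.3. Method and credit

The strategy resembles that of Mondal [Mon]. He tests a global property at rank one points, establishes it there after an extension of valued fields, and induces that extension by one global finite étale cover. None of his statements is used below. His cover extracts roots of coordinates, which is impossible on a projective curve. Proposition 4.2 is the substitute.

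Section 3 follows the method of [Le] and [MT]. Section 6 is a version of the theorem of [PS]. Both are proved here because we need bounds on the derived length. Section 7 is in the spirit of [Ko] and [Po].

I know [O] only through its citation in [A1] and elsewhere. I claim no novelty for the full profinite case of Corollary B, and the methods, in particular Theorem 4.3, may overlap with those of [O]. The new claims are Theorem A, the other cases of Corollary B, and Theorem C. Only Theorem C depends on a recent preprint, namely [DMY].

## 2. Conventions and $\ell$-covers

In §§2–4, $X$ is a smooth projective connected curve of genus $g\geq2$ over $\bar K$. We write $X^{\rm an}$ for its Berkovich space over $C=\mathbb C_p$, and $\mathcal H(x)$ for completed residue fields [Be]. By GAGA and invariance of $\pi_1$, the finite étale covers of $X$ and of $X^{\rm an}$ are the same. They can therefore be built by gluing along open sets.

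A *cover* means a connected finite étale cover. It has *length $\le d$* if the group of its Galois closure is a $\Sigma$-group of derived length $\le d$. Galois closures and composita preserve this bound. Bounds add in towers, by the embedding into a wreath product.

The dual graph $\Gamma_X$ of the stable reduction embeds in $X^{\rm an}$. It is connected and contains every type 2 point whose residue curve has positive genus. Étale covers of the stable reduction lift to the stable model. In particular, finite coverings of $\Gamma_X$ give covers of $X$, called *topological*.

A point $a\in X(\bar K)$ has a neighbourhood basis of open discs on which a given local parameter $t$ is a coordinate. Let $\eta(r)$ be the Gauss point of $\{|t|\le r\}$. For small radii, this family of points does not depend on $t$. If $r\notin p^{\mathbb Q}$, then $\eta(r)$ has type 3, and the annuli $r'<|t|<r''$ around it form a neighbourhood basis.

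We use the standard description of Galois covers of degree prime to $p$ by admissible covers (see [Sa1]). They correspond to Galois covers of a closed surface $S$ of genus $g$, cut along disjoint essential simple loops with dual graph $\Gamma_X$. The nodes and components upstairs correspond to the lifted loops and pieces. Over the annulus of an edge, the cover is a union of Kummer covers whose degree is the order of the loop in the Galois group.

**Lemma 2.1.** Let $X^\sharp\to X$ be obtained by passing twice to the maximal abelian cover of exponent $\ell^2$.

(a) Every component of the stable reduction of $X^\sharp$ has positive geometric genus.

(b) If $y\in (X^\sharp)^{\rm an}$ lies over a type 3 point $x\in\Gamma_X$, then $\ell$ divides $[\mathcal H(y):\mathcal H(x)]$.

(c) For any $X$, the graph of the topological cover with group $H_1(\Gamma_X,\mathbb Z/\ell^2)$ has no cycle of length $\le3$.

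*Proof.* We first show that no loop is separating after the first step. A lift of a nonseparating loop has nonzero image in $H_1(S,\mathbb Z)$, so it is nonseparating. A separating loop gives a decomposition $H_1(S,\mathbb Z/\ell^2)=A_1\oplus A_2$ with both $A_i\ne0$. Its lifts and the preimages of its two sides form the complete bipartite graph on $A_1\sqcup A_2$, which has no separating edge.

A nonseparating loop is primitive in homology, so it has order $\ell^2$ in the second step. This gives (b). A rational component has $n\ge3$ branches at nodes, and $-2+n(1-\ell^{-2})>0$. So Riemann–Hurwitz gives (a).

For (c), a cycle upstairs projects to a closed path without backtracking that crosses each edge a net number of times divisible by $\ell^2\geq4$. No such path has length 1, 2 or 3. ∎

## 3. Ramification close to a given point

**Proposition 3.1.** Let $D\subset X^{\rm an}$ be an open disc with coordinate $t$, centred at $a\in X(\bar K)$. There are a type 3 point $\eta=\eta(r)\in D$ and a cover $Y\to X$ of length $\le6$ such that $t$ is an $\ell$-th power in $\mathcal H(y)$ for every $y$ over $\eta$.

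Let $q>1$ be a power of $\ell$. If $\mathbb Z/q=\langle\sigma\rangle$ acts on an abelian variety $A$, put $A^{\rm new}=(1-\sigma^{q/\ell})A$. Up to an isogeny of $\ell$-power degree, this is the factor cut out by the $p$-integral idempotent $1-\frac1\ell\sum_{i=0}^{\ell-1}\sigma^{iq/\ell}$.

**Lemma 3.2** (after Raynaud and Tamagawa). Let $B$ be a smooth projective connected curve of genus $\gamma\ge1$ over $\bar{\mathbb F}_p$. For every large power $q$ of $\ell$, there is a connected étale $\mathbb Z/q$-cover $B'\to B$ with $\operatorname{Jac}(B')^{\rm new}$ ordinary.

*Proof.* For $\gamma=1$ the new part is zero, so let $\gamma\geq2$. By [Ra, Théorème 4.1.1], there is a divisor $\Theta\subset\operatorname{Jac}(B)$ such that Frobenius $H^1(B,L)\to H^1(B,L^p)$ is injective for $L\notin\Theta$.

Fix a very ample class $H$. Choose $\gamma-1$ hyperplane sections through $0$ that together cut $[q]\Theta$ in a finite set. Pulling them back by $[q]$ shows that $\Theta$ contains at most $q^{2\gamma-2}(\Theta\cdot H^{\gamma-1})$ points killed by $q$. There are at least $q^{2\gamma-1}$ cyclic subgroups of order $q$. So for large $q$, one of them has no generator on $\Theta$.

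For the corresponding cover, the new part of $H^1(B',\mathcal O)$ is $\bigoplus H^1(B,L)$, summed over the generators $L$. Frobenius is injective on it, which proves the lemma. ∎

*Proof of Proposition 3.1.*

**Step 1: a cycle in the graph.** Suppose $X$ has good reduction, and consider its cover with group $G=(\mathbb Z/p)^{2g}$. If this cover had good reduction, $G$ would act faithfully on that reduction, since the genus is at least 2. By Riemann–Hurwitz we would get an étale $G$-cover of the reduction of $X$. This is impossible, because the $p$-rank is at most $g$. So after a cover of length $\le1$, the graph has an edge.

Suppose the graph is a tree with $E\geq1$ edges. Its leaves have positive genus. Take an étale $\mathbb Z/\ell$-cover of the stable reduction that is connected over two of the leaves. Its graph has $\ell E$ edges and at most $\ell(E-1)+2\le\ell E$ vertices, so it has a cycle.

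Covers are local isomorphisms at classical points. So, at a cost of 2 in length, we may assume that $\Gamma_X$ has a cycle. Fix a surjection $\tau:H_1(\Gamma_X,\mathbb Z)\to\mathbb Z$, and let $X_n\to X$ be the resulting topological $\mathbb Z/\ell^n$-cover.

**Step 2: formal tori.** Apply Lemma 3.2, with one value of $q$, to all normalized components of positive genus of the stable reduction. Take trivial torsors on the rational components, glue at the nodes, and lift. This gives a $\mathbb Z/q$-cover $X'\to X$ that is étale on stable models. If all components are rational, then $H_1(\Gamma_X,\mathbb Z)$ has rank $g\geq2$. In that case take $q=\ell$, and let $X'$ be a topological cover independent of $\tau \bmod \ell$.

In either case $Z_n=X'\times_XX_n$ is a connected abelian cover of $X$. The abelian variety $P=\operatorname{Jac}(Z_n)^{\rm new}$ has dimension
$$h=(q-q/\ell)\,\ell^n(g-1).$$

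Choose a finite extension $K_1/\mathbb Q_p$, with residue field $k$, over which the following are defined: the stable models of $X$ and $X'$, the group action, all components, nodes and branches, and a point of $X'$ above $a$. Topological covers split over rational points. So every $Z_n$ is defined over the same field $K_1$ and has a $K_1$-point $z$ above $a$.

The normalization of the reduction of $Z_n$ consists of $\ell^n$ copies of that of $X'$. Let $\hat P$ be the formal group of the Néron model of $P$. Applying the idempotent above to $\operatorname{Pic}^0$ of the reduction shows that $\hat P_k$ is an extension of $\hat A^{\ell^n}$ by a power of $\hat{\mathbb G}_m$. Here $A/k$ is an ordinary abelian variety independent of $n$.

Thus $\hat P$ is of multiplicative type. It becomes $\hat{\mathbb G}_m^h$ over the integers of the completed maximal unramified extension $\breve K_1$. Let $\Lambda\cong\mathbb Z_p^h$ be its character group, and let $\phi$ be the Frobenius of $\breve K_1/K_1$. Then $\Psi(\phi)\Lambda=0$ for a monic $\Psi\in\mathbb Z_p[T]$ independent of $n$. Namely, $\Psi$ is $T-1$ times the characteristic polynomial of $\phi$ on the character group of $\hat A$.

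**Step 3: a suitable order of vanishing.** Define $j:Z_n\to P$ by $j(w)=(1-\sigma^{q/\ell})[w-z]$. The map
$$\Lambda\to H^0(Z_n,\Omega^1)\otimes_{K_1}\breve K_1,\qquad \lambda\mapsto\omega_\lambda=j^*(d\lambda/\lambda)$$
is $\mathbb Z_p$-linear and $\phi$-equivariant. It is injective because $\operatorname{Jac}(Z_n)\to P$ is surjective.

Filter $\Lambda$ by $\operatorname{ord}_z\omega_\lambda$. The leading coefficient in a $K_1$-rational parameter embeds each graded piece in $\{x\in\breve K_1:\Psi(\phi)x=0\}$. This is the solution space of a linear difference equation, so its $K_1$-dimension is at most $\deg\Psi$. Hence at least $h/([K_1:\mathbb Q_p]\deg\Psi)$ different orders occur, and this number grows like $\ell^n$.

All these orders are at most $q\ell^n(2g-2)$, so only $O(n)$ of them have the form $p^i-1$ with $i\geq0$. We can therefore fix $n$ and $\lambda\neq0$ such that the prime-to-$p$ part $e'$ of $e=\operatorname{ord}_z\omega_\lambda+1$ is greater than 1.

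**Step 4: points of positive genus.** Near $z$, the function $u=\lambda\circ j$ is analytic, and $\log u$ vanishes to order $e$. So $u=\exp(\theta^e)$ for a coordinate $\theta$ on a small disc $D'$ around $z$. We identify $D'$ with a disc around $a$ inside $D$.

Let $Y'$ be a component of the pullback of $[p^m]:P\to P$ along $j$. The preimage under $[p^m]$ of the open polydisc $\hat P^{\rm an}$ is a disjoint union of torsion translates of $\hat P^{\rm an}$. On each translate, $\lambda\circ[p^m]$ is a $p^m$-th power. So $u$ is a $p^m$-th power on the preimage of $D'$ in $Y'$.

For large $i$, let $\xi_i\in D'$ be the Gauss point of the disc $|\theta^e|\le|p|^{\,i-1+p/(p-1)}$. The series $u_i=\exp(\theta^e/p^{i-1})$ converges there, and $u_i^{p^{i-1}}=u$. So if $i\le m$ and $y\in (Y')^{\rm an}$ lies over $\xi_i$, then $u_i$ is a $p$-th power in $\mathcal H(y)$.

Put $\varpi=\zeta_p-1$. Up to smaller terms, $u_i=1+\varpi^pT^e$, where $T$ is a constant multiple of $\theta$ with $|T(\xi_i)|=1$. Write a $p$-th root of $u_i$ as $1+\varpi v$. Reduction gives
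$$\bar v^p-\bar v=\bar T^e .$$
This curve has genus $(p-1)(e'-1)/2>0$. So $y$ has positive genus and lies in $\Gamma_{Y'}$.

**Step 5: conclusion.** Take $m$ large. The image of $\Gamma_{Y'}$ in the original curve is connected and contains $\xi_{m-1}$ and $\xi_m$. So it contains each Gauss point between them, since such a point separates the two. Choose one of type 3 and call it $\eta=\eta(r)$.

Let $Y$ be the Galois closure of $(Y')^\sharp$ over the original curve. Its length is at most $2+1+1+2=6$. By Lemma 2.1(b), the Galois extension $\mathcal H(y)/\mathcal H(\eta)$ has degree divisible by $\ell$ for one point $y$ over $\eta$, and hence for all.

The field $\mathcal H(\eta)$ has algebraically closed residue field and value group $|C^\times|\,r^{\mathbb Z}$. So its finite tame extensions are obtained by extracting roots of $t$. Wild inertia is a $p$-group, so $t^{1/\ell}\in\mathcal H(y)$. ∎

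## 4. Prescribing roots

The first step removes branch points by cutting and pasting.

**Lemma 4.1.** Let $B\subset X(\bar K)$ be finite, let $G$ be a finite group, and let $T$ be a $G$-torsor on $X^{\rm an}\setminus B$. Let $D_b$ be disjoint open discs with coordinates $t_b$, centred at the points $b\in B$. Let $Y\to X$ be a cover and let $N\geq1$. Suppose that for each $b$:

- $T$ becomes trivial over $D_b\setminus\{b\}$ after adjoining $t_b^{1/N}$;
- there is a type 3 point $\eta(r_b)\in D_b$ such that $t_b$ is an $N$-th power in $\mathcal H(y)$ for all $y$ over it.

Then there is a $G$-torsor on all of $Y$ that is isomorphic to the pullback of $T$ on an open set containing the preimage of $X^{\rm an}\setminus\bigcup D_b$.

*Proof.* Functions close to 1 are $N$-th powers. So $t_b$ is an $N$-th power near each of the finitely many points over $\eta(r_b)$. The map $Y^{\rm an}\to X^{\rm an}$ is closed, so $t_b$ is an $N$-th power on the preimage of a thin annulus $r_b'<|t_b|<r_b''$. The pullback of $T$ is trivial there.

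Keep this pullback over the complement of the discs $|t_b|\le r_b'$. Take the trivial torsor over the discs $|t_b|<r_b''$. Glue the two over the annuli. ∎

**Proposition 4.2.** Let $f\in\bar K(X)^\times$, let $N\geq1$, and let $x\in X^{\rm an}$ be a point not of type 1. There is a cover $Y\to X$ such that $f$ is an $N$-th power in $\mathcal H(y)$ for every $y$ over $x$. If $N=p$, one can take $Y$ of length $\le8$.

*Proof.* We first imitate $f^{1/N}$ by a branched cover whose ramification indices all equal $\ell$.

Let $a_i$ be the zeros and poles of $f$, with orders $n_i$. Choose disjoint discs $D_i=\{|t_i|<1\}$ centred at the $a_i$, with $t_i\in\bar K(X)$ and $x\notin D_i$. Take them so small that $f/t_i^{n_i}$ is the $N$-th power of a unit on $D_i$. Put
$$E=X^{\rm an}\setminus\bigcup_i\{|t_i|\le|p|\},\qquad A_i=E\cap D_i .$$

For a small $\epsilon\in\bar K^\times$, let $W_i\to D_i$ be the restriction of the map $\mathbb P^1_w\to\mathbb P^1$ given by $t_i=\epsilon/(1-w^\ell)$. It is a $\mu_\ell$-cover branched at $t_i=0$ and $t_i=\epsilon$. Over $A_i$ it splits into the sheets
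$$w=\zeta\,(1-\epsilon/t_i)^{1/\ell},\qquad\zeta\in\mu_\ell .$$
Glue the $W_i$ to $E\times\mu_\ell$ along these sheets. This gives a $\mu_\ell$-cover $W\to X^{\rm an}$ branched over a finite set $B\subset X(\bar K)$.

Fix $\zeta_0\in\mu_\ell\setminus\{1\}$. The function $\psi=(w-\zeta_0)/(w-1)$ is a unit on $W_i$, because its zero and its pole lie over $t_i=\infty$. By the binomial series, $\psi$ equals
$$c\,t_i(1+\delta),\qquad c\,t_i^{-1}(1+\delta),\qquad c\,(1+\delta)$$
on the sheet $1$, the sheet $\zeta_0$ and any other sheet, respectively. Here $c\in C^\times$ and $\delta$ depend on the sheet, and $|\delta|\le|\epsilon/p|$. For small $\epsilon$, each $c(1+\delta)$ is an $N$-th power. So the following glue to an étale $\mu_N$-torsor $Z\to W$:

- the torsor of $N$-th roots of $f$ on $E\times\{1\}$;
- that of $f^{-1}$ on $E\times\{\zeta_0\}$;
- the trivial torsor on the other copies of $E$;
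- that of $\psi^{n_i}$ on $W_i$.

Over $X^{\rm an}\setminus B$, the trivializations of the tower $Z\to W\to X^{\rm an}$ form a torsor $T$ under the metabelian group $G=\mu_N\wr\mu_\ell$. Near $b\in B$, the cover $W$ is obtained by extracting an $\ell$-th root of a coordinate $t_b$, and $Z\to W$ splits near the point above $b$. So $t_b^{1/\ell}$ trivializes $T$ on a small punctured disc $D_b\setminus\{b\}$. Choose the discs $D_b$ disjoint and not containing $x$.

Apply Proposition 3.1 to each $D_b$, and let $Y_1$ be a compositum of the resulting covers. It has length $\le6$. Lemma 4.1, with exponent $\ell$, gives a $G$-torsor on $Y_1$. Let $Y$ be a component of it.

If $y\in Y^{\rm an}$ lies over $x$, then $T$ is trivial over $\mathcal H(y)$. So the fibre of $Z$ splits completely over $\mathcal H(y)$, and $f$ is an $N$-th power there. If $N=p$, then $G$ is a $\{p,\ell\}$-group, so $Y$ has length $\le6+2$. ∎

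**Theorem 4.3.** Let $Z\to X$ be a finite morphism of smooth projective connected curves over $\bar K$. Let $U\subset X^{\rm an}$ be an open neighbourhood of its branch points. There is a cover $Y\to X$ such that $Z\times_XY\to Y$ splits completely over the preimage of $X^{\rm an}\setminus U$.

*Proof.* We may assume $Z\to X$ is Galois, of degree $N$. Around each branch point $b$, choose a small disc $D_b\subset U$ with coordinate $t_b\in\bar K(X)$, such that $t_b^{1/N}$ trivializes $Z$ over $D_b\setminus\{b\}$. Take these discs disjoint.

Apply Proposition 4.2 to each $t_b$ at a type 3 point $\eta(r_b)\in D_b$, and take a compositum. Lemma 4.1 gives a torsor on this compositum. Let $Y$ be a component of that torsor. ∎

## 5. Proof of Theorem C

We may enlarge $K$ freely, and we may assume that $X$ is geometrically connected. We use two results.

- **[DMY, Theorem 1].** After a finite extension of $K$, there is a finite surjection $Z\to X$ of smooth projective curves such that $\mathbb L|_Z$ is semistable. In particular, it is semistable at every classical point.
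- **[Sh].** Every classical point of $X$ has an affinoid neighbourhood on which, after a finite extension of $K$, $\mathbb L$ is semistable at every classical point.

**Genus at least 2.** Take $Z$ geometrically connected. After enlarging $K$, each branch point of $Z\to X$ lies in a small open disc, defined over $K$, on which $\mathbb L$ is pointwise semistable. Let $V$ be the complement of these discs. It is quasi-compact.

Theorem 4.3 gives a cover $Y\to X$, which we may assume is defined over $K$. Let $V_Y\subset Y$ be the preimage of $V$. Over $C$, the space $Z\times_XV_Y$ is a disjoint union of copies of $V_Y$. The geometric connected components of a quasi-compact rigid space are defined over a finite extension. So after enlarging $K$, the map $V_Y\to X$ factors through $Z$.

Every classical point of $Y$ now maps to a classical point of $Z$ or of one of the discs. Hence $\mathbb L$ is semistable there.

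**Genus at most 1.** A de Rham representation is semistable if its Jordan–Hölder factors are, since inertia acts on $D_{\rm pst}$ through a finite group. So we may replace $\mathbb L[1/p]$ by its semisimplification $\rho$. By the classical $p$-adic monodromy theorem, we may assume that $\rho$ is semistable at some $o\in X(K)$. In genus 0 we have $\pi_1(X)=G_K$, and we are done.

In genus 1, we may assume that the elliptic curve $(X,o)$ has good or split multiplicative reduction. The restriction of $\rho$ to the Tate module $\pi_1(X_{\bar K})$ is a sum of characters over $\bar{\mathbb Q}_p$. After enlarging $K$, each of them is $G_K$-invariant. After pulling back along a suitable $[N]$, this restriction therefore factors through the torsion-free quotient of $(T_pX)_{G_K}$.

For good reduction this quotient is zero, by the Weil bounds. For a Tate curve it classifies the topological $p$-power covers, which split at every classical point. In both cases every classical stalk of $\rho$ is a restriction of the stalk at $o$, so it is semistable. ∎

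## 6. A section fixes a Berkovich point

From now on $X/K$ is as in §1.1. Inside an algebraic closure of $K(X)$, let $F_d$ be the union of the function fields of the covers of $X_{\bar K}$ of length $\le d$. Then $\Pi_d(X)=\operatorname{Gal}(F_d/K(X))$.

Call a cover *invariant* if its function field is Galois over $K(X)$. Invariant covers are cofinal among those of length $\le d$.

Let $s$ be a section of $\Pi_d(X)$, and let $Y$ be an invariant cover of length $\le j\le d$. The action of $G_K$ through $s$ descends $Y$ to a curve $Y_s$ over $K$, compatibly with the maps between covers. Since length bounds add,
$$\Pi_{d-j}(Y_s)\to G_K\ \text{ has a section.}\tag{6.1}$$

**Lemma 6.1** (after Stix [St]). Let $Y$ be a smooth projective geometrically connected curve of genus $\gamma\geq2$ over a finite extension $L$ of $\mathbb Q_p$, with $\ell\mid\gamma-1$. If $\Pi_1(Y)\to G_L$ has a section, then $Y$ has a closed point of degree prime to $\ell$.

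*Proof.* Let $J$ be the Jacobian and $W=\operatorname{Pic}^1_Y$. The section descends the geometric cover $[\ell^i]$ of $W$ to a map $W_i\to W$ over $L$. Here $W_i$ is a $J$-torsor with $\ell^i[W_i]=[W]$ in $H^1(L,J)$.

By Tate duality, $H^1(L,J)$ is dual to the virtually pro-$p$ group $J(L)$. So its $\ell$-primary part is finite. Hence the order $P$ of $[W]$, which is the period of $Y$, is prime to $\ell$.

By Lichtenbaum [Li, Theorem 7], $P$ divides $\gamma-1$, the index of $Y$ is $P$ or $2P$, and the index is $P$ if $(\gamma-1)/P$ is even. So the index is prime to $\ell$, also when $\ell=2$. ∎

**Proposition 6.2.** Let $s$ be a section of $\Pi_{n+6}(X)$. Then $s(G_K)$ fixes a point of $\varprojlim Y^{\rm an}$, where $Y$ runs over the invariant covers of length $\le n$.

*Proof.* By compactness, it suffices to find a fixed point on each $Y^{\rm an}$. We may pass to a higher invariant cover for this. The constructions of Lemma 2.1 are canonical, so we may assume that $Y$ is invariant of length $\le n+3$ and satisfies:

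- $\ell\mid g(Y)-1$;
- all components of its stable reduction have positive genus;
- $\Gamma_Y$ has no cycle of length $\le3$. In particular, the components are smooth.

Choose a finite Galois extension $K'/K$ over which $Y_s$ has stable reduction. Let $K''$ be the maximal unramified extension of $K'$, with uniformizer $\varpi$, and let $\mathcal Y$ be the stable model over $\mathcal O_{K''}$. Every point of $Y(\bar K)$ specializes to a *cell* of $\Gamma_Y$: a vertex if its reduction is a smooth point, and an edge if its reduction is a node.

**Claim.** Let $c_1,c_2$ be cells with disjoint closures. There is a finite étale map $Z\to Y_{s,K''}$, whose monodromy group is a metabelian $\ell$-group, with the following property. Let $L/K''$ be finite of degree prime to $\ell$, and let $y\in Y_s(L)$. Then the fibre $Z_y$ splits completely if $y$ specializes to $c_1$, and does not if $y$ specializes to $c_2$.

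To prove this, let $m$ be a common multiple of the thicknesses of the nodes. Let $V$ be $m$ times the sum of the components indexed by the vertices of $\bar c_2$. It is a Cartier divisor on $\mathcal Y$. Its local equation is $1$ along the stratum of $c_1$ and $\varpi^m$ along the stratum of $c_2$.

Let $q$ be a power of $\ell$ not dividing $m$. Since all components have positive genus, there is an étale $\mathbb Z/q$-torsor $\mathcal Y'\to\mathcal Y$ that is connected over each component. The pullback of $\mathcal O(V)$ then has degree divisible by $q$ on every component. By the Kummer sequence and proper base change, the degrees give an injection
$$\operatorname{Pic}(\mathcal Y')/q\hookrightarrow H^2(\mathcal Y',\mu_q)=\bigoplus_{\text{components}}\mathbb Z/q .$$
So this pullback is $\mathcal M^{\otimes q}$ for a line bundle $\mathcal M$. Let $Z$ be the $\mu_q$-torsor, on the generic fibre of $\mathcal Y'$, of $q$-th roots in $\mathcal M$ of the canonical section of $\mathcal O(V)$.

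The ring $\mathcal O_L$ is strictly henselian, so $y$ has $q$ lifts to $\mathcal Y'(\mathcal O_L)$. Over each lift, $Z$ is the Kummer torsor of a local equation of $V$. Its valuation is $0$ in the case of $c_1$. In the case of $c_2$ it is $m[L:K'']$, which is not divisible by $q$. This proves the Claim.

Choose an invariant cover $Y_1$ of length $\le n+5$ that dominates $Y$ and geometrically splits these finitely many $Z$. The pullback of each $Z$ to $(Y_1)_{s,K''}$ then comes from a finite $G_{K''}$-set, on which $G_{K''}$ acts through an $\ell$-group. A subgroup of index prime to $\ell$ has the same image in that group. So the fibres at points of degree prime to $\ell$ are either all completely split, or none of them is.

Let $\mathcal S$ be the set of cells of $\Gamma_Y$ reached by points of $(Y_1)_s(\bar K)$ of degree prime to $\ell$ over $K'$. Then:

- $\mathcal S$ is nonempty, by (6.1) and Lemma 6.1;
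- $\mathcal S$ is $G_K$-stable, because $K'/K$ is Galois;
- the closures of any two cells of $\mathcal S$ meet, by the Claim and the preceding paragraph.

In a graph with no cycle of length $\le3$, pairwise meeting closed cells have a common point. So the intersection of the closures of the cells of $\mathcal S$ is a vertex or a closed edge, and it is $G_K$-stable. The vertex, or the midpoint of the edge, is a fixed point. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A(1).* A rational point gives a section. Conversely, let $s$ be a section of $\Pi_{22}(X)$. Proposition 6.2, with $n=16$, gives a fixed point $\tilde x$. If its image in $X^{\rm an}$ has type 1, then it lies in $X(C)^{G_K}$, which is $X(K)$ by Ax–Sen–Tate. We assume the image is not of type 1 and derive a contradiction.

The point $\tilde x$ defines an absolute value on $F_{16}$ that is invariant under $G_K$, acting through $s$. After enlarging $K$, we may assume that a uniformizer $\pi$ of $K$ satisfies $|\pi|>|p|$.

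Inside the completion of $F_{16}$, let $H$ be the closure of $K(X)$. Put
$$E_i=H\cdot F_{8i},\qquad M_i=E_i^{G_K}\qquad(i=0,1,2).$$
The group $G_K$ fixes $H$ and acts on $E_i$ with open stabilizers. These fields are algebraic over the complete field $H$, so they are henselian. By Galois descent, $E_i^{G_L}=M_i\otimes_KL$ for every finite extension $L/K$.

**Step 1: roots.** For $i=0,1$, every element of $E_i$ is a $p$-th power in $E_{i+1}$. Indeed, apply Proposition 4.2 to the covers of length $\le 8i$, at the image of $\tilde x$. It shows that every element of $F_{8i}$ is a $p$-th power in the completion of $F_{8i+8}$. Now use the density of $F_{8i}$ in $E_i$ and Hensel's lemma.

It follows that for every finite $L/K$ and $i=0,1$,
$$(M_i\otimes_KL)^\times\subset L^\times\cdot\big((M_{i+1}\otimes_KL)^{\times}\big)^p.\tag{7.1}$$
To see this, write an element $f$ of the left side as $y^p$ with $y\in E_{i+1}$. Then $\sigma\mapsto\sigma y/y$ is a continuous cocycle $G_L\to\mu_p$. By Hilbert 90 it equals $\sigma\mapsto\sigma\beta/\beta$ for some $\beta\in\bar K^\times$, and $\beta^p\in L$. So $f=\beta^p(y/\beta)^p$ with $y/\beta$ fixed by $G_L$.

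**Step 2: $\pi$ is a $p$-th power up to a principal unit.** The field $H$ has infinite dimension over $K$, so it is not locally compact. Hence its residue field is infinite or its value group is dense. In either case there are infinitely many $a_j\in\mathcal O_H$ with
$$|\pi(a_j-a_k)^p|>|p|\qquad(j\ne k).$$
In the first case take lifts of distinct residues. In the second take elements with distinct absolute values close to 1.

The group $K^\times/K^{\times p}$ is finite. So by (7.1), two of the $a_j$, say $a$ and $b$, satisfy
$$\frac{1+\pi a^p}{1+\pi b^p}=w^p\qquad\text{for some }w\in M_1 .$$
Then
$$(w-1)^p\equiv w^p-1\equiv\frac{\pi(a-b)^p}{1+\pi b^p}\pmod{p\,\mathcal O_{M_1}} .$$
The right side has absolute value greater than $|p|$. Therefore $\pi=z^pu$, where $z=(w-1)/(a-b)\in M_1$ and $u\in M_1$ satisfies $|u-1|<1$.

**Step 3: norms.** Let $L/K$ be unramified of degree $p$, and write $\mathrm N$ for the norm from $M_i\otimes_KL$ to $M_i$. Choose $\alpha\in\mathcal O_L$ of trace 1. Then $\mathrm N(1+\alpha T)=1+T+\cdots$ lies in $\mathcal O_K[T]$. By Hensel's lemma, $u=\mathrm N(u')$ for some $u'\in M_1\otimes_KL$.

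By (7.1), $u'=c\,y^p$ with $c\in L^\times$ and $y\in M_2\otimes_KL$. Hence
$$\pi/\mathrm N(c)=\big(z\,\mathrm N(y)\big)^p .$$
The element $z\,\mathrm N(y)\in M_2$ is algebraic over $K$ and fixed by $G_K$, so it lies in $K$. But $\pi/\mathrm N(c)$ has valuation congruent to $1$ modulo $p$. This is the desired contradiction. ∎

*Proof of Theorem A(2).* Geometric sections lift. For the converse we use the standard limit argument [Ta]. Let $s$ be a section of $\Pi_{n+22}(X)$. For each invariant cover $Y$ of length $\le n$, the compact set $Y_s(K)$ is nonempty, by (6.1) and part (1).

An element of $\varprojlim Y_s(K)$ is a place of $F_n$ that is fixed by $s(G_K)$ and lies over a point $a\in X(K)$. Its decomposition group maps isomorphically onto $G_K$. So the induced section of $\Pi_n(X)$ is a section attached to $a$. ∎

*Proof of Corollary B.* Take $\Sigma=\{p,\ell\}$. The class $\mathcal C$ contains all solvable $\Sigma$-groups. Let $\tilde F$ be the function field of the universal pro-$\mathcal C$ cover of $U_{\bar K}$, and let $s$ be a section.

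The invariant $\mathcal C$-covers of $U_{\bar K}$ whose compactification $Y$ has genus at least 2 are cofinal. For such a $Y$, the field $\tilde F$ contains the function fields of all covers of $Y$ of length $\le22$. So $\Pi_{22}(Y_s)\to G_K$ has a section, and $Y_s(K)\neq\emptyset$ by Theorem A. As above, $s(G_K)$ fixes a place of $\tilde F$ over a point of $\bar U(K)$.

For proper $U$, distinct rational points give non-conjugate sections already in the geometrically pro-$p$ quotient, by [Mo, Theorem C]. This gives the bijection. ∎
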